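\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\renewcommand{\S}{{\mathbb S}}
\renewcommand{\H}{{\mathbb H}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Lipschitz extensions between Heisenberg groups]{The Lipschitz extension property for all pairs of Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\H^n$ denote the $n$-th Heisenberg group with its Carnot--Carath\'eodory metric. We show that $(\H^n,\H^m)$ has the Lipschitz extension property exactly when $m>n$, or when $m=n$ and $n$ is even.
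\end{abstract}

\maketitle

\section{Introduction}

One of the basic questions about a pair of metric spaces $(X,Y)$ is whether Lipschitz maps from subsets of $X$ into $Y$ can be extended with a controlled loss. The pair has the {\it Lipschitz extension property} if, for some constant $C$, every Lipschitz map $f\colon A\to Y$ with $A\subset X$ is the restriction of a map $F\colon X\to Y$ with $\Lip(F)\le C\cdot\Lip(f)$.

The classical examples are $(X,\R)$, due to McShane~\cite{McShane}, and pairs of Euclidean spaces, due to Kirszbraun~\cite{Kirszbraun}. For non-linear targets, the method of Whitney coverings used by Johnson, Lindenstrauss and Schechtman~\cite{JLS} was developed by Lang and Schlichenmaier~\cite{LS} into a general criterion. It requires $Y$ to be Lipschitz connected up to the Nagata dimension of $X$.

The Heisenberg group $\H^m$, of topological dimension $2m+1$, is Lipschitz connected only in dimensions below $m$. Balogh and F\"assler~\cite{BF} showed that $(\R^n,\H^m)$ and $(\H^n,\H^m)$ fail to have the extension property when $n>m$, and asked about the other pairs of Heisenberg groups. Extensions into $\H^m$ from low-dimensional Euclidean domains go back to Gromov~\cite[\S3.5]{GromovCC}. Wenger and Young~\cite{WY} proved the extension property for every domain of Nagata dimension at most $m$, which covers $(\H^n,\H^m)$ for $m\ge 2n+1$. Balogh, Lang and Pansu~\cite{BLP} then found a new obstruction: for odd $n$, Lipschitz self-maps of $\H^n$ have non-negative local degrees, and as a result $(\H^n,\H^n)$ does not have the extension property. They singled out $(\H^{2k},\H^{2k})$ and $(\H^1,\H^2)$ as open cases. To our knowledge, no other pair with $n\le m\le 2n$ has been decided since.

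\medskip
In this paper we decide all of the remaining pairs.

\begin{theorem}\label{main}
Let $m,n\ge1$. The pair $(\H^n,\H^m)$ has the Lipschitz extension property if and only if either $m>n$, or $m=n$ and $n$ is even.
\end{theorem}

The ``only if'' part is contained in \cite{BF} and \cite{BLP}; we prove the ``if'' part. Thus the two known obstructions are the only ones.

The idea is to give up Lipschitz connectedness and to build the extension from contact immersions. After rounding to lattices, only finitely many local extension problems occur along a Whitney covering, up to similarity. It is therefore enough to solve each of them without any estimate. For $m>n$ this is done by Gromov's $h$-principle for contact immersions.

For $m=n$ the $h$-principle applies only near a hypersurface, and it leaves holes. We fill them by the folding trick of Po\'enaru~\cite{Poenaru}. The main difficulty is to produce a fold, since the usual smooth fold is not a contact map. For even $n$ we construct a self-similar substitute, which is a Lipschitz retraction of $\H^n$ onto a vertical half-space. The construction rests on the following observation. A neighborhood of a Legendrian sphere can be collapsed onto that sphere by a Lipschitz map, and the collapsed region may carry any contact structure. This lets us pass from tight to overtwisted structures and back, so that the classification theorem of Borman, Eliashberg and Murphy~\cite{BEM} can be applied.

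\medskip
Section 2 fixes notation and states the results from contact topology that we use. In Section 3 we construct Lipschitz maps between homotopic contact structures on a manifold of dimension at least five. Section 4 contains the construction of the fold, and Section 5 the proof of Theorem~\ref{main}. The case $m>n$ does not depend on Sections 3 and 4.

\section{The Heisenberg metric and flexibility results from contact topology}

We write points of $\H^n=\R^n\times\R^n\times\R$ as $(x,y,t)$, with the product
$$(x,y,t)\ast(x',y',t')=(x+x',\,y+y',\,t+t'+2(y\cdot x'-x\cdot y')).$$
The form $\theta=dt-2(y\cdot dx-x\cdot dy)$ is a left invariant contact form, and $\delta_s(x,y,t)=(sx,sy,s^2t)$, $s>0$, are the dilations. A {\it similarity} is a composition of a dilation and a left translation; it is an affine map of $\R^{2n+1}$. The Carnot--Carath\'eodory metric $d_{cc}$ is geodesic. It is bi-Lipschitz equivalent to the Kor\'anyi metric $d_K(p,q)=\|p^{-1}\ast q\|$, where $\|(x,y,t)\|^4=(|x|^2+|y|^2)^2+t^2$. All balls $B(p,r)$ are open Kor\'anyi balls; their boundaries are smooth.

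With $z=x+iy$, define an involution of $\H^n_*:=\H^n\setminus\{0\}$ by
$$\iota(z,t)=\left(\frac{\bar z}{|z|^2+it},\ \frac{t}{|z|^4+t^2}\right).$$
This is the Kor\'anyi inversion~\cite{KR} followed by $(z,t)\mapsto(\bar z,-t)$. It preserves $\ker\theta$, reverses its coorientation, and satisfies
\begin{equation}\label{inversion}
\iota\circ\delta_s=\delta_{1/s}\circ\iota,\qquad \|\iota(p)\|=\frac1{\|p\|},\qquad d_K(\iota(p),\iota(q))=\frac{d_K(p,q)}{\|p\|\,\|q\|}.
\end{equation}
The compactification $\H^n\cup\{\infty\}$ is the standard contact sphere, and $\iota$ extends to a diffeomorphism of it exchanging $0$ and $\infty$.

\begin{lemma}\label{gluing}
Let $A\subset\H^n$ be closed and non-empty. Suppose that $F\colon\H^n\to\H^m$ is $L$-Lipschitz on $A$ and locally $L$-Lipschitz on $\H^n\setminus A$. Suppose also that for each $p\notin A$ there is $e\in A$ such that $d_{cc}(p,e)$ and $d_{cc}(F(p),F(e))$ are at most $L\,d_{cc}(p,A)$. Then $\Lip(F)\le L(L+2)$.
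\end{lemma}

\begin{proof}
For $p\notin A$ and $e'\in A$ the triangle inequality, applied through $e$, gives $d_{cc}(F(p),F(e'))\le L(L+2)\,d_{cc}(p,e')$. Now join two given points by a geodesic. If it meets $A$, split it at a point of $A$. If not, use the local bound along it.
\end{proof}

Contact structures are smooth and cooriented. Contactomorphisms and contact immersions preserve the coorientations unless we say otherwise. A map $h\colon(M,\xi)\to(M',\xi')$ is called {\it locally Lipschitz} if it is so for Carnot--Carath\'eodory metrics; the choice of these metrics is irrelevant. Suppose that $h$ is continuous and that $M$ is covered by finitely many closed smooth domains, on each of which $h$ is smooth with $dh(\xi)\subset\xi'$. Then $h$ is locally Lipschitz, because it takes horizontal curves to horizontal curves with locally bounded distortion of length.

We use the following elementary facts freely; see \cite[Chapter 2]{Geiges}. A contact vector field can be {\it cut off}, by multiplying its Hamiltonian with a bump function. Diffeomorphic closed Legendrian submanifolds have contactomorphic neighborhoods. A germ of a contactomorphism of $\H^n$ at $0$ is the germ of a compactly supported one.

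\medskip
We now state the deeper results that we need. Let $U\subset\H^n$ be open and $m\ge n$. A {\it formal contact immersion} $G$ from $U$ to $\H^m$ is a fiberwise injective bundle map $TU\to T\H^m$, covering a smooth map $g$, such that $G^*\theta$ is a positive multiple of $\theta$ and $G^*d\theta$ is a positive multiple of $d\theta$ on $\ker\theta$. It is {\it holonomic} where $G=dg$; there $g$ is a contact immersion. The following $h$-principle for isocontact immersions is due to Gromov~\cite[\S3.4.3]{GromovPDR}; see also \cite[Chapter 16]{EM}.

\begin{theorem}\label{gromov}
Let $P\subset\H^n$ be a compact polyhedron. Assume that $m>n$, or that $m=n$ and $P$ has positive codimension.
\begin{enumerate}
\item[(a)] Let $G$ be a formal contact immersion to $\H^m$, defined near $P$ and holonomic near a subpolyhedron $P'$. Then, on some neighborhood of $P$, $G$ is homotopic to a holonomic one by a homotopy that is stationary near $P'$.
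\item[(b)] If two contact immersions defined near $P$ are homotopic as formal contact immersions, then they are joined by a smooth path of contact immersions of some neighborhood of $P$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{modify}
Let $P\subset U$ be as in Theorem~\ref{gromov}. Let $G$ be a formal contact immersion on $U$ that is holonomic near a relatively closed set $C\subset U$. Then $G$ can be changed on a compact subset of $U\setminus C$ so as to become holonomic near $C\cup P$.
\end{corollary}

\begin{proof}
Subdivide $P$ so that $G$ is holonomic near a subpolyhedron $P'\supset P\cap C$. Part (a) gives a homotopy $G_\tau$ on an open set $V\supset P$ that is stationary on an open set $V'\supset P'$. The closed set $C\setminus V'$ misses $P$. Take a function $\chi$ with values in $[0,1]$ that equals $1$ near $P$ and has compact support in $V\setminus(C\setminus V')$. Replace $G$ by $G_{\chi(p)}$ at each $p\in V$.
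\end{proof}

An {\it almost contact structure} is a cooriented hyperplane field with a symplectic form on it, given up to a positive factor. It orients the manifold. On a vector space, the structures of this kind that induce a given orientation form a connected set, since the matrices of positive determinant act transitively on them. For the definition of {\it overtwisted} contact structures we refer to \cite{BEM}. It asks for the presence of a certain compact $2n$-dimensional disc with a model contact germ. The next statement is \cite[Theorems 1.1 and 1.2]{BEM}, combined with Gray's stability theorem.

\begin{theorem}\label{bem}
Let $M$ be a connected manifold of odd dimension.
\begin{enumerate}
\item[(a)] An almost contact structure on $M$ that is a contact structure near a closed set $A$ is homotopic to a contact structure, relative to a neighborhood of $A$. If $M\setminus A$ is non-empty and connected, the latter can be chosen overtwisted.
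\item[(b)] If two overtwisted contact structures on $M$ are joined by a compactly supported homotopy of almost contact structures, then a compactly supported isotopy carries one to the other.
\end{enumerate}
\end{theorem}

A {\it formal Legendrian embedding} of an $n$-manifold $\Lambda$ in $(M^{2n+1},\xi)$ is an embedding $e$ together with a path of bundle monomorphisms $E^s\colon T\Lambda\to TM$ over $e$, such that $E^0=de$ and $E^1$ has Lagrangian image in $\xi$. A Legendrian embedding is a formal one with $E^s\equiv de$.

\begin{theorem}[{\cite[Theorem 7.16]{CE}, \cite{Murphy}}]\label{legendrian}
If $n\ge2$ and $\Lambda$ is closed, every formal Legendrian embedding is connected to a Legendrian embedding through formal Legendrian embeddings.
\end{theorem}

Let $D$ be the Dehn twist of $T^*\S^n$. The open book with page $T^*\S^n$ and monodromy $D$ supports the standard contact sphere, in the sense of Giroux~\cite{Giroux}. The one with monodromy $D^{-1}$ is the negative stabilization of the trivial open book, and its total space is again diffeomorphic to $\S^{2n+1}$. The following is a special case of a theorem of Casals, Murphy and Presas~\cite[Theorem 1.1]{CMP}.

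\begin{theorem}\label{cmp}
For $n\ge2$, the open book with page $T^*\S^n$ and monodromy $D^{-1}$ supports an overtwisted contact structure.
\end{theorem}

\section{Lipschitz maps between homotopic contact structures}

In this section $M$ is a manifold without boundary of dimension $2n+1\ge5$. For contact structures $\xi,\xi'$ on $M$ we write $\xi\succ\xi'$ if there is a map $h\colon M\to M$ with the following properties:
\begin{enumerate}
\item[(D1)] $h\colon(M,\xi)\to(M,\xi')$ is locally Lipschitz;
\item[(D2)] $h$ is homotopic to the identity through continuous maps that equal the identity outside a fixed compact set;
\item[(D3)] there is a dense open set $O\subset M$ such that $h\colon(h^{-1}(O),\xi)\to(O,\xi')$ is a contactomorphism.
\end{enumerate}
The relation is transitive: for a composition $h_2\circ h_1$ one takes $O=h_2(h_2^{-1}(O_2)\cap O_1)$. It is also local: if $\xi=\xi'$ outside a compact subset of an open set $U$, and $\xi\succ\xi'$ on $U$, then $\xi\succ\xi'$ on $M$. The goal of the section is the following statement.

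\begin{proposition}\label{flexible}
Let $M$ be connected, and let $\xi_0,\xi_1$ be contact structures joined by a compactly supported homotopy of almost contact structures. Then $\xi_0\succ\xi_1$.
\end{proposition}

We begin with the collapse mentioned in the introduction. It uses the classical identification of the complement of $\S^n$ in $\S^{2n+1}\subset\C^{n+1}$ with the unit tangent bundle of real hyperbolic space.

\begin{lemma}\label{collapse}
Let $\Lambda\subset(M,\xi)$ be a Legendrian submanifold diffeomorphic to $\S^n$. Then $\Lambda$ has an open neighborhood $N$ such that $\xi'\succ\xi$ for every contact structure $\xi'$ that equals $\xi$ outside a compact subset of $N$.
\end{lemma}

\begin{proof}
First let $M=\S^{2n+1}\subset\C^{n+1}$ with the contact form $\alpha=x\cdot dy-y\cdot dx$, and let $\Lambda=\{y=0\}$. The manifold $\S^n\times\R^{n+1}$, with coordinates $(v,w)$ and contact form $v\cdot dw$, is the space of cooriented contact elements of $\R^{n+1}$. For $|w|\le1$ put $\rho=1-|w|^2$ and
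$$\beta(v,w)=\frac{2w-i\,(\rho v+2(v\cdot w)w)}{1+|w|^2-2i\,v\cdot w}.$$
This is a smooth map, and $\beta(v,w)=w$ for $|w|=1$. We claim that $\beta$ takes values in $\S^{2n+1}$, that
\begin{equation}\label{beta}
\beta^*\alpha=\frac{4\rho}{(1+|w|^2)^2+4(v\cdot w)^2}\;v\cdot dw,
\end{equation}
and that $\beta$ maps $\{|w|<1\}$ bijectively onto $\S^{2n+1}\setminus\Lambda$.

To see this, let $\langle\cdot,\cdot\rangle$ be the Lorentz form on $\R\times\R^{n+1}$, extended complex bilinearly, and set
$$e=(1+|w|^2,\,2w),\qquad \nu=(2v\cdot w,\ \rho v+2(v\cdot w)w).$$
One computes
$$\langle e,e\rangle=-\rho^2,\quad \langle\nu,\nu\rangle=\rho^2,\quad \langle e,\nu\rangle=0,\quad \langle\nu,de\rangle=2\rho\,v\cdot dw.$$
The vector $\omega=e-i\nu$ equals $\omega_0\cdot(1,\beta)$ and satisfies $\langle\bar\omega,\omega\rangle=0$. Hence $|\beta|=1$, and $|\omega_0|^2\beta^*\alpha=\operatorname{Im}\langle\bar\omega,d\omega\rangle=2\langle\nu,de\rangle$, which is \eqref{beta}. A point $z\in\S^{2n+1}$ lies outside $\Lambda$ exactly when $z\cdot z\ne1$. In that case $(1,z)$ has a unique complex multiple $a-ib$ with $a$ in the upper unit hyperboloid and $b$ a unit tangent vector at $a$. Since $(v,w)\mapsto(e/\rho,\nu/\rho)$ parametrizes these pairs by the Poincar\'e ball, the claim follows.

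Fix $0<a_0<a<1$ and a diffeomorphism $\chi\colon[0,a]\to[0,1]$ that is the identity on $[0,a_0]$. It defines a radial diffeomorphism from $\{|w|\le a\}$ to $\{|w|\le1\}$. Let $\tilde\chi$ be the induced contactomorphism of the spaces of contact elements. Put $N=\S^{2n+1}\setminus\beta(\{|w|\le a\})$ and define a continuous self-map of the sphere by
$$h(\beta(v,w))=\begin{cases}\beta(\tilde\chi(v,w)),&|w|\le a,\\ w/|w|,&a\le|w|\le1.\end{cases}$$
Deforming $a$ to $1$ and $\chi$ to the identity gives a homotopy from $h$ to the identity. The restriction $h\colon\overline N\to\Lambda$ is smooth away from $\Lambda$. We replace it by a homotopic smooth map $\overline N\to\Lambda$, without changing it near $\partial N$.

On $\overline N$ the differential of $h$ sends {\it all} tangent vectors into $\xi$. On the complement of $N$, the map $h$ is smooth up to the boundary and sends $\xi=\xi'$ into $\xi$, by \eqref{beta}. This gives (D1), and (D3) holds with $O=\S^{2n+1}\setminus\Lambda$.

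The map and the homotopy are the identity on $\beta(\{|w|\le a_0\})$ and preserve the complement of this set. As $a_0\to1$, that complement shrinks to $\Lambda$. So the construction can be transplanted to a neighborhood of any Legendrian sphere.
\end{proof}

The next lemma is an instance of Giroux's construction of gradient-like contact vector fields from open books; compare \cite{CM}.

\begin{lemma}\label{book}
There is an overtwisted contact manifold $(S,\zeta)$, diffeomorphic to $\S^{2n+1}$, with disjoint Legendrian spheres $\Lambda,\Lambda^*$ and a contact flow that moves each compact subset of $S\setminus\Lambda$ into any given neighborhood of $\Lambda^*$.
\end{lemma}

\begin{proof}
On the standard sphere take $\Lambda=\{y=0\}$, $\Lambda^*=\{x=0\}$, and the contact flow obtained by radial projection from $(x,y)\mapsto(e^{-s}x,e^sy)$. It has the required dynamics, and its Hamiltonian is $2x\cdot y$. The set $\Pi=\{|x|=|y|,\ x\cdot y>0\}$ is a page of the open book $\arg(z\cdot z)$, whose monodromy is $D$. The flow identifies $\{x\cdot y>0\}$ with $\Pi\times\R$, and there $\alpha/(2x\cdot y)=ds+\lambda$ for a form $\lambda$ on $\Pi$. Write points of $\Pi$ as $e^{i\pi/4}(a+ib)$ with $a\cdot b=0$ and $|a|>|b|$. Then $q=a/|a|$ and $p=-2|a|\,b/(|a|^2-|b|^2)$ identify $(\Pi,\lambda)$ with $(T^*\S^n,p\cdot dq)$.

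Let $\psi$ be a power of $D$. Since $n\ge2$, we have $\psi^*\lambda=\lambda+d\ell$ with $\ell$ compactly supported. The map $(u,s)\mapsto(\psi(u),s-\ell(u))$ extends by the identity to a contactomorphism of $\S^{2n+1}\setminus(\Lambda\cup\Lambda^*)$ that commutes with the flow. Use it to glue $\S^{2n+1}\setminus\Lambda^*$ to $\S^{2n+1}\setminus\Lambda$. The result is a closed contact manifold $(S,\zeta)$ carrying a flow with the same dynamics.

This operation cuts the sphere along a page and reglues it by $\psi$, so it inserts $\psi$ into the monodromy. The usual description of this insertion uses the collar of $\Pi$ given by the Reeb flow of $\alpha/|z\cdot z|$ instead of our flow. The difference is immaterial. The two Hamiltonians agree on $\Pi$, so interpolating between them gives a contact isotopy between the two collars near any compact part of $\Pi$. Moreover, conjugating $D$ by the Liouville flow makes $\ell$ as small as we like, so that the regluing takes place inside these collars.

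Choose $\psi=D^{\pm2}$ so that the new monodromy is $D^{-1}$, and apply Theorem~\ref{cmp}.
\end{proof}

\begin{lemma}\label{overtwist}
For every non-empty contact manifold $(M,\xi)$ there is an overtwisted contact structure $\xi'$, equal to $\xi$ outside a compact set, with $\xi\succ\xi'$.
\end{lemma}

\begin{proof}
Take $S,\zeta,\Lambda,\Lambda^*$ from Lemma~\ref{book}. Let $\zeta_0$ be a contact structure on $S$ that is contactomorphic to the standard one and induces the same orientation as $\zeta$.

We first show that $\zeta_0$ can be chosen equal to $\zeta$ near $\Lambda^*$. On the complement of a point, which is contractible, $\zeta$ and $\zeta_0$ are homotopic as almost contact structures. So there is a path $G^s$ of automorphisms of the bundle $TS|_{\Lambda^*}$ such that $G^0=\id$ and $G^1$ carries the almost contact structure $\zeta$ to $\zeta_0$. Restricted to $T\Lambda^*$, it makes the inclusion $e_0$ of $\Lambda^*$ a formal Legendrian embedding for $\zeta_0$. By Theorem~\ref{legendrian}, a path $(e_\tau,E^s_\tau)$ connects it to a Legendrian embedding $e_1$.

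We now lift homotopies twice. First extend $E^1_\tau$ to isomorphisms $G^1_\tau\colon TS|_{\Lambda^*}\to e_\tau^*TS$ carrying $\zeta$ to $\zeta_0$, with $G^1_0=G^1$. Then extend $E^s_\tau$ to linear isomorphisms $G^s_\tau$ with $G^s_0=G^s$ and $G^s_1=G^1_1$ for all $s$. In particular, $G^0_\tau$ is a path of isomorphisms extending $de_\tau$, from the identity to $G^1_1$.

By the Legendrian neighborhood theorem, $e_1$ extends to a contact embedding $\phi$ of a neighborhood of $\Lambda^*$ in $(S,\zeta)$ into $(S,\zeta_0)$. Both $d\phi|_{\Lambda^*}$ and $G^1_1$ extend $de_1$ and carry $\zeta$ to $\zeta_0$. At each point the isomorphisms with these two properties form a contractible set, so $d\phi|_{\Lambda^*}$ and $G^1_1$ are homotopic through such isomorphisms. By uniqueness of tubular neighborhoods, $\phi$ is isotopic to the inclusion near $\Lambda^*$. Hence it agrees near $\Lambda^*$ with a diffeomorphism of $S$, and we replace $\zeta_0$ by its pull-back under this diffeomorphism.

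Choose a point $o\in S\setminus\Lambda$ outside some overtwisted disc of $\zeta$. Let $N$ be given by Lemma~\ref{collapse} for $\Lambda\subset(S\setminus\{o\},\zeta)$. The flow of Lemma~\ref{book} preserves $\zeta$. Pulling $\zeta_0$ back by this flow for a long time, we arrange that $\zeta_0=\zeta$ outside a compact subset of $N$. Then $\zeta_0\succ\zeta$ on $S\setminus\{o\}$.

Since $(S\setminus\{o\},\zeta_0)$ is contactomorphic to $\H^n$, the lemma holds for $M=\H^n$. A dilation moves the whole construction into an arbitrarily small ball, and Darboux's theorem gives the general case.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{flexible}]
Choose a Legendrian sphere in a Darboux chart of $(M,\xi_1)$, a neighborhood $N$ as in Lemma~\ref{collapse}, and a small closed ball $K\subset N$. By Lemma~\ref{overtwist}, there is an overtwisted structure $\xi_0'$ with $\xi_0\succ\xi_0'$ that equals $\xi_0$ outside a compact subset of $\Int K$.

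Restrict the given homotopy to $M\setminus\Int K$, and extend it over $K$ as a homotopy starting at $\xi_0'$. It ends at an almost contact structure that equals $\xi_1$ outside $K$. By Theorem~\ref{bem}(a), a further homotopy supported in a slightly larger ball in $N$ turns this into an overtwisted contact structure $\xi_1'$. Theorem~\ref{bem}(b) gives $\xi_0'\succ\xi_1'$, and Lemma~\ref{collapse} gives $\xi_1'\succ\xi_1$. Thus $\xi_0\succ\xi_0'\succ\xi_1'\succ\xi_1$.
\end{proof}

\section{A Lipschitz fold of the Heisenberg group}

Throughout this section $n$ is even. Let $X^\pm=\{\pm x_1>0\}\subset\H^n$.

\begin{proposition}\label{fold}
There is a Lipschitz map $F\colon\H^n\to\H^n$ that commutes with $\delta_4$, is the identity on $\overline{X^+}$, and maps $X^-$ into $X^+$. Moreover, for some non-empty open set $O\subset X^+$, it maps $F^{-1}(O)\cap X^-$ onto $O$ by a contactomorphism that reverses the coorientation.
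\end{proposition}

\begin{proof}
Let $W$ be the subgroup $\{x_1=0\}$, and let $e_1$ be the first coordinate vector. Each point is uniquely of the form $w\ast se_1$ with $w\in W$, and then $s=x_1$. The reflection
$$r(w\ast se_1)=w\ast(-se_1)$$
is an orientation reversing diffeomorphism. It commutes with the group generated by the dilations and the left translations by $W$. This group acts simply transitively on $X^+$ and preserves the two contact structures
$$\xi_0=\ker(-r^*\theta),\qquad \xi_1=\ker\theta.$$
Since $n$ is even, replacing $\theta$ by $-\theta$ changes the sign of $\theta\wedge(d\theta)^n$. So $\xi_0$ and $\xi_1$ induce the same orientation of $X^+$. They are therefore homotopic at one point, and the group action spreads this to a path $\eta_\tau$, $0\le\tau\le1$, of invariant almost contact structures from $\xi_0$ to $\xi_1$.

Let $\Gamma=W\cap\Z^{2n+1}$. This is a cocompact lattice in $W$ with $\delta_4\Gamma\subset\Gamma$. We have $\Gamma\backslash X^+=M_0\times(0,\infty)$, where $M_0=\Gamma\backslash W$ is closed and connected. Choose a smooth function $\chi\colon(0,\infty)\to[0,1]$ with $\chi(4s)=\chi(s)$, $\chi=0$ near $1$, and $\chi=1$ near $2$. The almost contact structure $\eta=\eta_{\chi(x_1)}$ is invariant under $\Gamma$ and $\delta_4$.

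By Theorem~\ref{bem}(a), on $M_0\times[1,4]$ the structure $\eta$ is homotopic to a contact structure $\xi_2$, relative to a neighborhood of $M_0\times\{1,2,4\}$. Lift $\xi_2$ and the homotopy to $\{1\le x_1\le4\}$, and extend both to $X^+$ by $\delta_4$-invariance. Because $\delta_4\Gamma\subset\Gamma$, the extensions are $\Gamma$-invariant on $\{0<x_1\le4\}$.

Passing through $\eta$, we obtain compactly supported homotopies from $\xi_0$ to $\xi_2$ on $M_0\times(1,4)$, and from $\xi_2$ to $\xi_1$ on $M_0\times(\frac12,2)$. Proposition~\ref{flexible} yields a map on each of these two manifolds. By (D2), these maps lift to $\Gamma$-equivariant self-maps of the slabs $\{1<x_1<4\}$ and $\{\frac12<x_1<2\}$ that are the identity near the boundary. Extend the lifts so that they commute with $\delta_4$. We get locally Lipschitz maps
$$h_1\colon(X^+,\xi_0)\to(X^+,\xi_2),\qquad h_2\colon(X^+,\xi_2)\to(X^+,\xi_1),$$
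both satisfying (D3). Their composition $h=h_2\circ h_1$ satisfies (D3), commutes with $\delta_4$, and is $\Gamma$-equivariant on $\{0<x_1\le1\}$.

Define $F=\id$ on $\overline{X^+}$ and $F=h\circ r$ on $X^-$. The map $r\colon(X^-,\ker\theta)\to(X^+,\xi_0)$ is a contactomorphism reversing the coorientation. Hence $F$ is locally Lipschitz on $X^-$ and has all the stated properties, except possibly the global Lipschitz bound.

The slab $\{-\frac12\le x_1\le-\frac18\}$ is compact modulo $\Gamma$, and its images under the powers of $\delta_4$ cover $X^-$. By equivariance there is a constant $L$ such that $F$ is locally $L$-Lipschitz on $X^-$ and $d_{cc}(F(p),p)\le L|s|$ for $p=w\ast se_1\in X^-$. Since $|s|=d_{cc}(p,w)=d_{cc}(p,\overline{X^+})$, Lemma~\ref{gluing} shows that $F$ is Lipschitz.
\end{proof}

Two folds combine to a zigzag across a spherical shell, which is the form in which we shall use them.

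\begin{proposition}\label{zigzag}
There are $\epsilon\in(0,\frac18)$ and a locally Lipschitz map $Z\colon\H^n_*\to\H^n_*$ such that
$$Z(p)=p\quad\text{for }\|p\|\ge\tfrac14,\qquad Z(p)=\delta_{1/\epsilon}(p)\quad\text{for }\|p\|\le2\epsilon.$$
\end{proposition}

\begin{proof}
The map $F$ of Proposition~\ref{fold} commutes with $\delta_4$ and $F^{-1}(0)=\{0\}$. So $\|F(p)\|\ge c\|p\|$ for some $c>0$. By \eqref{inversion}, $\iota\circ F\circ\iota$ is Lipschitz. Hence $F$ extends to a Lipschitz self-map of the contact sphere $\H^n\cup\{\infty\}$ fixing $\infty$.

Take $q\in O$ and let $q'$ be its preimage in $X^-$. Then $F^{-1}(q)=\{q,q'\}$, and $q'$ is not a value of $F$. Conjugate $F$ by a contactomorphism of the sphere that sends $q$ to $\infty$ and $q'$ to $0$. The resulting map $\Phi_0$ sends $\H^n_*$ into itself and is the identity near $\infty$. Near $0$, the map $\iota\circ\Phi_0$ is a contactomorphism fixing $0$, so it has the same germ as a compactly supported contactomorphism $\psi$ of $\H^n$. Thus $\Phi=\Phi_0\circ\psi^{-1}$ is a locally Lipschitz self-map of $\H^n_*$, and for some $R>1$ we have
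$$\Phi=\id\ \text{ on }\{\|p\|\ge R\},\qquad \Phi=\iota\ \text{ on }\{\|p\|\le1/R\}.$$

Put $\mu=1/(8R^2)$ and
$$Z_0=\begin{cases}\Phi&\text{on }\{\|p\|\ge\mu R\},\\ \delta_{1/\mu}\circ\iota\circ\Phi\circ\delta_{1/\mu}&\text{on }\{\|p\|\le1/R\}.\end{cases}$$
By \eqref{inversion}, both expressions equal $\iota$ on the overlap. Moreover $Z_0=\id$ for $\|p\|\ge R$, and $Z_0=\delta_{1/\mu^2}$ for $\|p\|\le\mu/R$. Take $\epsilon=\mu^2$ and $Z=\delta_{1/(4R)}\circ Z_0\circ\delta_{4R}$.
\end{proof}

\begin{remark}
On the shell $\{\epsilon<\|p\|<\frac14\}$, the map $Z$ has degree $-1$ over every point $q$ with $\frac14<\|q\|<1$. By the degree estimate of \cite{BLP}, no such map exists for odd $n$. The parity of $n$ enters our construction in the comparison of the orientations induced by $\xi_0$ and $\xi_1$.
\end{remark}

\section{The extension of a partially defined Lipschitz map}

We first use the zigzag to fill the holes left by Theorem~\ref{gromov} when $m=n$. Let $\Sigma=\partial B(0,1)$.

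\begin{lemma}\label{ball}
Let $n$ be even. Let $G$ be a formal contact immersion to $\H^n$, defined near $\overline{B(0,1)}$, covering $g$, and holonomic near $\Sigma$. Then there is a Lipschitz map $u\colon\overline{B(0,1)}\to\H^n$ that equals $g$ near $\Sigma$.
\end{lemma}

\begin{proof}
In left invariant frames, $G$ is a map from a ball into the product of $\H^n$ with a connected matrix group. So it is homotopic to the differential of the identity. By Theorem~\ref{gromov}(b), there is a smooth path $g_\tau$ of contact immersions of a neighborhood $V$ of $\Sigma$ with $g_0=g$ and $g_1=\id$.

Cut off the generator of the flow $\delta_{e^s}$ to obtain a contact flow $\phi_s$ with compact support in $V$, without changing the generator near $\Sigma$. Define $j\colon\H^n_*\to V$ by $j(\delta_{e^s}p)=\phi_s(p)$ for $p\in\Sigma$. This map is the identity near $\Sigma$ and intertwines the two flows, so it is a contact immersion. Replacing $g_\tau$ by $g_\tau\circ j$, we may assume that all $g_\tau$ are contact immersions of $\H^n_*$, with $g_0=g$ and $g_1=\id$ near $\Sigma$.

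The time dependent vector field $-(dg_\tau)^{-1}\partial_\tau g_\tau$ is a contact vector field, and $g_\tau$ is constant along its trajectories. Cut it off so that it is unchanged for $\frac34\le\|p\|\le\frac32$ and supported in $\{\frac12<\|p\|<2\}$. For an integer $l$ and $0\le k<l$, let $\psi_k$ be its flow from time $k/l$ to time $(k+1)/l$. If $l$ is large, trajectories starting near $\Sigma$ stay for this time in the region where the field is unchanged. So the contact immersion $h_k=g_{(k+1)/l}\circ\psi_k$ equals $g_{k/l}$ near $\Sigma$, and equals $g_{(k+1)/l}$ for $\|p\|\le\frac12$.

With $Z$ and $\epsilon$ from Proposition~\ref{zigzag}, define
$$u_k=\begin{cases}h_k&\text{on }\{\frac14\le\|p\|\le1\},\\ g_{(k+1)/l}\circ Z&\text{on }\{\epsilon\le\|p\|\le\frac12\}.\end{cases}$$
The two definitions agree on the overlap. The map $u_k$ is Lipschitz, equals $g_{k/l}$ near $\Sigma$, and equals $g_{(k+1)/l}\circ\delta_{1/\epsilon}$ near $\{\|p\|=\epsilon\}$. Hence the maps $u_k\circ\delta_{\epsilon^{-k}}$ on $\{\epsilon^{k+1}\le\|p\|\le\epsilon^k\}$, for $0\le k<l$, and the map $\delta_{\epsilon^{-l}}$ on $\{\|p\|\le\epsilon^l\}$ fit together to the required $u$.
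\end{proof}

\begin{proposition}\label{filling}
Let $n$ be even and let $U\subset\H^n$ be bounded and open. Let $G$ be a formal contact immersion from $U$ to $\H^n$, covering $g$, that is holonomic outside a compact set $K\subset U$. Then there is a locally Lipschitz map $U\to\H^n$ that equals $g$ outside a compact subset of $U$.
\end{proposition}

\begin{proof}
Let $R$ bound all coordinates on $U$. For small $\gamma>0$, tile $\R^{2n+1}$ by Euclidean translates of the box $[-\gamma,\gamma]^{2n}\times[-3nR\gamma,3nR\gamma]$. We may assume that the boxes $Q_1,\dots,Q_l$ meeting $K$ lie in $U$. Apply Corollary~\ref{modify} with $P=\bigcup\partial Q_j$ and with $C$ the relative closure of $U\setminus\bigcup Q_j$. After this, $G$ is holonomic outside a compact subset of $\bigcup\Int Q_j$. So we can treat each box $Q=Q_j$ separately.

Let $c=(a,b,t_0)$ be the center of $Q$. The flow $p\mapsto c\ast\delta_{e^s}(c^{-1}\ast p)$ is generated by the contact vector field
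$$\bigl(x-a,\ y-b,\ 2(t-t_0)-2b\cdot(x-a)+2a\cdot(y-b)\bigr).$$
On $Q$, the last two terms together have absolute value at most $4nR\gamma$. So this field points strictly outward along every face of $Q$.

Cutting off its backward flow, we obtain a contactomorphism $\psi$ with compact support in $\Int Q$ that moves the non-holonomic part of $G$ in $Q$ into a ball $B(c,r)$ whose closure lies in $\Int Q$. Apply Lemma~\ref{ball}, after a similarity, to $G\circ d\psi^{-1}$ on this ball. On the rest of $Q$ keep the base map of $G\circ d\psi^{-1}$, which is a contact immersion there and has not been changed near $\partial Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By \cite{BF} and \cite{BLP} only the ``if'' part remains. Assume that $m>n$, or that $m=n$ is even, and let $f\colon A\to\H^m$ be Lipschitz. We may assume that $A$ is closed and non-empty, and, after a dilation of the target, that $f$ is $1$-Lipschitz for the Kor\'anyi metrics. We write $d=d_K$ and $\Omega=\H^n\setminus A$. All constants and finite sets below depend only on $n$ and $m$.

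\smallskip
{\it Step 1: a Whitney covering with finitely many patterns.}
The integer points form cocompact subgroups of $\H^n$ and $\H^m$. Choose $\kappa$ so that, in both groups, every point is at distance less than $\kappa$ from an integer point. Let $(p_i,r_i)_{i\in I}$ be the family of all pairs with
$$r_i\in2^{\Z},\qquad p_i\in\delta_{r_i}\Z^{2n+1},\qquad 10\kappa r_i\le d(p_i,A)\le30\kappa r_i.$$
Choose $e_i\in A$ nearest to $p_i$, and $q_i\in\delta_{r_i}\Z^{2m+1}$ with $d(q_i,f(e_i))<\kappa r_i$. Define similarities
$$\sigma_i(p)=p_i\ast\delta_{r_i}p,\qquad \sigma_i'(q)=q_i\ast\delta_{r_i}q.$$
Put $B=B(0,\kappa)$, $B'=B(0,2\kappa)$, $B_i=\sigma_i(B)$ and $B_i'=\sigma_i(B')$.

The balls $B_i$ cover $\Omega$: given $p\in\Omega$, take $r\in2^\Z$ with $11\kappa r\le d(p,A)<22\kappa r$, and a point of $\delta_r\Z^{2n+1}$ at distance less than $\kappa r$ from $p$. On $B_i'$ we have $8\kappa r_i\le d(\cdot,A)\le32\kappa r_i$.

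Call $i$ and $j$ {\it neighbors} if $B_i'\cap B_j'\ne\emptyset$. In that case $\frac14\le r_j/r_i\le4$, and both $d(p_i,p_j)$ and $d(q_i,q_j)$ are at most a constant times $r_i$. Also, $p_i,p_j$ lie in the group $\delta_{r_i/4}\Z^{2n+1}$, and $q_i,q_j$ lie in $\delta_{r_i/4}\Z^{2m+1}$. Therefore $\sigma_i^{-1}\sigma_j$ and $\sigma_i'^{-1}\sigma_j'$ belong to finite sets. In particular, the number of neighbors of an index is bounded, and the covering is locally finite in $\Omega$. Choose a coloring $c\colon I\to\{1,\dots,N\}$, with $N$ a constant, such that distinct neighbors have distinct colors.

The {\it pattern} of $i$ is the set of triples $(\sigma_i^{-1}\sigma_j,\ \sigma_i'^{-1}\sigma_j',\ c(j))$, where $j$ runs over the neighbors of $i$, including $i$ itself. There are finitely many possible patterns.

For a map $G$ from $\Omega$ to $\H^m$, its {\it normalization} at $i$ is $\sigma_i'^{-1}\circ G\circ\sigma_i$, restricted to $B'$. For a formal contact immersion we use the differentials of the similarities in the same way. We carry out each of the following constructions for all $(A,f)$ at once. We say that the result has {\it finite type} if its normalizations, for all $A$, $f$ and $i$, form a finite set.

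We shall use the following principle. Suppose that $G$ has finite type and is modified on pairwise disjoint sets $U_i\subset B_i'$. Suppose that, in normalized form, $U_i$ and the modification on it depend only on the pattern of $i$ and on the normalization of $G$ at $i$. Then the result has finite type. Indeed, its normalization at $j$ is determined by the patterns and the old normalizations of $j$ and of its neighbors.

\smallskip
{\it Step 2: a formal solution.}
Fix a smooth function $\varphi\ge0$ with compact support in $B'$ that is positive on $B$, and put $\varphi_i=\varphi\circ\sigma_i^{-1}$. Using the affine structure of $\R^{2m+1}$, define
$$g_0=\frac{\sum_i\varphi_i\,q_i}{\sum_i\varphi_i}\colon\ \Omega\to\H^m.$$
Let $G_0$ be the formal contact immersion covering $g_0$ that is given, in left invariant frames, by the standard inclusion of the Lie algebra of $\H^n$ in that of $\H^m$. Similarities are affine, and $\sigma_i$ and $\sigma_i'$ have the same ratio. So the normalization of $G_0$ at $i$ is determined by the pattern of $i$, and $G_0$ has finite type.

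\smallskip
{\it Step 3: the $h$-principle.}
Let $P=\overline B$ if $m>n$, and $P=\partial B$ if $m=n$. For $0\le k\le N$, let $C_k$ be the union of the sets $\sigma_i(P)$ with $c(i)\le k$. It is closed in $\Omega$. We construct inductively formal contact immersions $G_k$ of finite type that are holonomic near $C_k$.

Given $G_{k-1}$, consider the indices $i$ of color $k$. The balls $B_i'$ are pairwise disjoint. The normalization of $G_{k-1}$ at $i$ and the set $B'\cap\sigma_i^{-1}(C_{k-1})$ take finitely many values, the latter being determined by the pattern. For each pair of values, fix once and for all a modification on $B'$ given by Corollary~\ref{modify}. Carrying out these modifications in the balls $B_i'$ produces $G_k$, which has finite type by the principle of Step 1.

Let $g_N$ be the map covered by $G_N$. If $m>n$, then $C_N=\Omega$. In this case $F:=g_N$ is a smooth contact immersion of finite type, and we go on to Step 5.

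\smallskip
{\it Step 4: filling the holes when $m=n$.}
The open sets
$$U_i=B_i\setminus\bigcup_{c(j)<c(i)}\overline{B_j}$$
are pairwise disjoint and cover $\Omega\setminus C_N$. Their boundaries lie in $C_N$. Hence $G_N|_{U_i}$ is holonomic outside a compact subset of $U_i$, and Proposition~\ref{filling} applies. After normalization only finitely many such filling problems occur, and we fix a solution of each. Replacing $g_N$ on every $U_i$ by the corresponding solution gives a map $F\colon\Omega\to\H^n$ of finite type. It is locally Lipschitz, since near each point outside $\bigcup U_i$ it equals the contact immersion $g_N$.

\smallskip
{\it Step 5: the estimate.}
The finitely many normalizations of $F$ are locally Lipschitz on $B'$. So there is a constant $L$ such that all of them are $L$-Lipschitz on $B$ and map $B$ into $B(0,L)$. Since $\sigma_i$ and $\sigma_i'$ have the same ratio, $F$ is $L$-Lipschitz on every $B_i$. For $p\in B_i$ we also have
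$$d(F(p),f(e_i))\le(L+\kappa)r_i,\qquad d(p,e_i)\le31\kappa r_i,\qquad d(p,A)\ge9\kappa r_i.$$
Set $F=f$ on $A$. By Lemma~\ref{gluing} and the equivalence of $d_K$ and $d_{cc}$, the map $F\colon\H^n\to\H^m$ is Lipschitz with a constant depending only on $n$ and $m$.
\end{proof}

We conclude with two comments. For $m>n$ the proof gives more than Theorem~\ref{main}: the extension is a smooth contact immersion outside the closure of $A$. On the other hand, the constants come from finitely many applications of $h$-principles, and the method gives no explicit bound for them in terms of $n$ and $m$.

\end{document}
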